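\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{q}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title[Non-uniqueness from steady states for the gSQG equations]{Non-uniqueness from steady states for the unforced generalized surface quasi-geostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

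\begin{abstract}
We prove that forward self-similar solutions to the unforced generalized surface quasi-geostrophic (gSQG) equations are not determined by their initial data, for every $0<s<1$. For $\max\{0,1-2s\}<\beta<1-s$, there are homogeneous steady states $r^{-\beta-2s}g(\theta)$ that are odd in $x_2$ and non-negative in the upper half-plane. We show that each of them is also the initial datum of a time-dependent self-similar solution. We further construct compactly supported steady states, smooth except at one point, from which vanishing viscosity limits depart immediately. This gives finite-energy non-uniqueness for every $0<s<1$. It holds in $L^1\cap L^p$ for all $p<2$ for the SQG equations ($s=1/2$), and in $L^1\cap L^2$ for all the more singular equations ($0<s<1/2$). Both results come from a Morawetz-type estimate, which is inherited by limits of odd smooth flows and violated by these steady states.
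\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The generalized surface quasi-geostrophic (gSQG) equations \cite{CFMR,CCCGW} are the family of active scalar equations on $\R^2$
\begin{equation}\label{eq:gSQG}
\omega_t+u\cdot\nabla\omega=0,\quad u=-\nabla^{\perp}\psi,\quad \psi=(-\Delta)^{-s}\omega=G*\omega,\quad 0<s<1,
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$ and
\[
G(z)=C(s)|z|^{2s-2},\quad C(s)=\frac{\Gamma(1-s)}{4^s\pi\Gamma(s)}.
\]
The value $s=1/2$ gives the SQG equations \cite{CMT}, and the limit $s\to1$ gives the 2D Euler equations. Global weak solutions exist for large classes of data with finite energy $\|\omega\|_{\dot H^{-s}}^2$ \cite{Res,Mar,CCCGW,DRY}. Their uniqueness fails in every supercritical Sobolev space for $1/2\le s\le1$ if an external force is allowed \cite{Vis,CFMS}. This paper concerns the problem without a force.

\subsection{Self-similar solutions}
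A solution to \eqref{eq:gSQG} is \emph{forward self-similar} with parameter $\beta$ if
\begin{equation}\label{eq:SS}
\omega(x,t)=\frac{1}{t^{a\mu}}\,\Omega\Big(\frac{x}{t^{\mu}}\Big),\quad a=\beta+2s,\quad \mu=\frac1{\beta+2}.
\end{equation}
Its initial datum is then homogeneous; in polar coordinates it reads
\begin{equation}\label{eq:H}
\bar\omega(x)=r^{-a}g(\theta).
\end{equation}
Garc\'ia and G\'omez-Serrano \cite{GGS} found self-similar spirals for nearly radial data and $1/2<s<1$. G\'omez-Serrano and Pasquariello \cite{GSP} found self-similar patches for $0<s<1/8$. For the Euler equations, large data were treated by Choi \cite{Cho1} and by Hou, Qin, Song, and Zhang \cite{HQSZ1}.

A homogeneous steady state is a self-similar solution with $\Omega=\bar\omega$. Abe, G\'omez-Serrano, and Jeong \cite{AGJ} constructed such states with odd profiles $g$ for all $0<s<1$, both for $\beta<-2s$ and for $\beta>\max\{0,1/2-s\}$; see also \cite{PC}. They suggested, for $-2<\beta<-2s$, that the dynamics near these states could lead to non-uniqueness.

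Having two self-similar solutions with one datum is the scenario for non-uniqueness proposed by Jia and \v{S}ver\'ak \cite{JS} for the Navier--Stokes equations and by Bressan, Murray, and Shen \cite{BM,BS} for the Euler equations. For \eqref{eq:gSQG} it leads to the following question.

\begin{q}\label{q}
Is a forward self-similar solution determined by its initial datum? In particular, must a homogeneous steady state remain at rest?
\end{q}

We answer both parts in the negative for every $0<s<1$, using steady states with $\beta>0$.

\subsection{The statement of the main results}
We use the standard symmetrized form of the nonlinearity \cite{Sch,Mar}. With $c_s=2(1-s)C(s)$ and $z^\perp=(-z_2,z_1)$, set
\begin{equation}\label{eq:N}
\cN(\omega,\phi)=\frac{c_s}{2}\iint\frac{(x-y)^\perp\cdot(\nabla\phi(x)-\nabla\phi(y))}{|x-y|^{4-2s}}\,\omega(x)\omega(y)\,dx\,dy .
\end{equation}
This equals $\int\omega u\cdot\nabla\phi\,dx$ for smooth $\omega$. The integral \eqref{eq:N} converges absolutely for $\omega$ in any of the spaces
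\begin{equation}\label{eq:X}
X=L^{p_1}(\R^2)+L^{p_2}(\R^2),\quad \frac{2}{1+s}<p_1\le p_2<\min\Big\{2,\frac{4}{1+2s}\Big\};
\end{equation}
see Lemma \ref{l:N}. Functions in $X$ have locally finite energy.

\begin{defn}
A \emph{weak solution} to \eqref{eq:gSQG} is a bounded and weakly continuous map $\omega:[0,\infty)\to X$, for some $X$ as in \eqref{eq:X}, such that
\begin{equation}\label{eq:weak}
\int\phi\,\omega(t)\,dx-\int\phi\,\omega(0)\,dx=\int_0^t\cN(\omega(t'),\phi)\,dt',\quad \phi\in C_c^\infty(\R^2),\ t>0 .
\end{equation}
\end{defn}

\begin{thm}\label{t:SS}
Let $0<s<1$, $\max\{0,1-2s\}<\beta<1-s$, and $a=\beta+2s$.
\begin{itemize}
\item[(i)] \textbf{(Existence)} There is a steady weak solution \eqref{eq:H} whose profile satisfies
\begin{equation}\label{eq:g}
g\in C^1(\T),\quad g(-\theta)=-g(\theta),\quad g\ge0\ \text{on }[0,\pi],\quad g\not\equiv0 .
\end{equation}
\item[(ii)] \textbf{(Non-uniqueness)} Let $\bar\omega$ be any steady weak solution satisfying \eqref{eq:H} and \eqref{eq:g}. Then there is a forward self-similar weak solution $\omega\in L^\infty(0,\infty;L^{2/a,\infty}(\R^2))$ with $\omega(0)=\bar\omega$ and
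\[
\omega(t)\neq\bar\omega\quad\text{for all }t>0 .
\]
Moreover, $\omega(t)\to\bar\omega$ in $L^p_{\rm loc}(\R^2)$ as $t\to0$ for all $1\le p<2/a$.
\end{itemize}
\end{thm}

Homogeneous data have infinite total energy. The second result shows that the same phenomenon occurs for compactly supported data. Set
\[
p_*(s)=\frac{4}{1+2s}\quad\text{for }0<s\le\frac12,\qquad p_*(s)=\frac{2s+3}{6s-1}\quad\text{for }\frac12<s<1 .
\]
In both cases $p_*(s)>2/(1+s)$, which is the critical exponent for the embedding $L^p\subset\dot H^{-s}$.

\begin{thm}\label{t:FE}
Let $0<s<1$ and $2/(1+s)<p<p_*(s)$. There is a compactly supported steady weak solution $\bar\omega\in L^p(\R^2)\cap C^\infty(\R^2\setminus\{0\})$, odd in $x_2$, with the following properties.
\begin{itemize}
\item[(i)] \textbf{(Non-uniqueness)} There is a weak solution $\omega$ with $\omega(0)=\bar\omega$ and $\omega(t)\ne\bar\omega$ for a.e.\ $t>0$. It satisfies $\omega(t)\to\bar\omega$ in $L^p$ as $t\to0$, and
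\begin{equation}\label{eq:adm}
\|\omega(t)\|_{\dot H^{-s}}\le\|\omega(0)\|_{\dot H^{-s}},\quad \|\omega(t)\|_{L^{q}}\le\|\omega(0)\|_{L^{q}},\quad 1\le q\le p,\ t\geq 0 .
\end{equation}
\item[(ii)] \textbf{(Inviscid limit)} Let $\omega^\nu$ solve $\omega^\nu_t+u^\nu\cdot\nabla\omega^\nu=\nu\Delta\omega^\nu$ with data in $C_c^\infty$ that are odd in $x_2$ and converge to $\bar\omega$ in $L^1\cap L^p$. Then every sequence $\nu\to0$ has a subsequence along which $\omega^\nu(t)$ converges weakly in $L^p$ for all $t$. Every such limit is a solution as in {\rm(i)}.
\end{itemize}
\end{thm}

In both theorems a solution may also rest at $\bar\omega$ for an arbitrary time before it starts to move. Each of these data therefore has a continuum of weak solutions.

\subsection{Three regimes of the parameter $s$}

\subsubsection{$1/2<s<1$}
At the Euler endpoint, non-uniqueness without a force and with $L^p$ vorticity was proved recently in \cite{Cho2,Coi,HQSZ2}. For $1/2<s<1$, the work \cite{CFMS} obtains non-uniqueness with a force, and without a force at $t=-\infty$. Theorems \ref{t:SS} and \ref{t:FE} give two unforced solutions that separate at a finite time.

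\subsubsection{$s=1/2$}
Convex integration produces non-unique SQG solutions with $\omega$ in spaces of negative order \cite{BSV,DGR,IL}. For $\omega$ in Marchand's class $L^p$, $p\ge4/3$, the best published exponent known to us is $p=4/3+10^{-5}$, due to Bru\`e, Jin, and Nguyen \cite{BJN} on the torus. Their theorem also provides a dense set of data and solutions that do not conserve energy. Theorem \ref{t:FE} concerns particular data on the plane, and it reaches every $p<2$. Theorem \ref{t:SS} covers $0<\beta<1/2$, the whole range in which the steady states of \cite{AGJ} with $\beta>0$ have locally finite energy.

\subsubsection{$0<s<1/2$}
Here $p_*(s)>2$, so uniqueness fails among $L^2$ weak solutions, the class of the existence theory in \cite{CCCGW}. We are not aware of an earlier non-uniqueness result in this regime in which $\omega$ is a function.

\subsubsection{Limitations}
The method does not reach Resnick's class $L^2$ for the SQG equations, because the functional $\cM$ below is then bounded on $L^2$. It does not apply to the less singular steady states with $\beta<-2s$. Finally, our steady states are not limits of odd smooth flows. The theorems therefore leave open whether vanishing viscosity selects a unique solution.

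\subsection{Ideas of the proof}

\subsubsection{The Morawetz estimate}
Let $H$ be the upper half-plane and $\bar y=(y_1,-y_2)$. A smooth decaying solution that is odd in $x_2$ satisfies
\begin{equation}\label{eq:formal}
\frac{d}{dt}\int_Hx_1\omega\,dx=\cM(\omega):=c_s\int_H\int_H\frac{x_2+y_2}{|x-\bar y|^{4-2s}}\,\omega(x)\omega(y)\,dx\,dy .
\end{equation}
The form $\cM$ is positive, whatever the sign of $\omega$. A localized version of \eqref{eq:formal} bounds the time integral of $\cM$, and this bound survives weak limits. A general weak solution need not obey it, since $x_1\operatorname{sgn}x_2$ is not an admissible test function. We exhibit steady weak solutions for which $\cM$ diverges at the origin. Approximate solutions starting from such a state must converge to a different solution.

For the Euler equations, the monotonicity \eqref{eq:formal} was used by Iftimie, Sideris, and Gamblin \cite{ISG}. The resulting space-time bound was used by Lopes Filho, Nussenzveig Lopes, and Xin \cite{LNX}. The positivity of $\cM$ is a form of the reflection positivity of Riesz kernels \cite{FL}. The strategy of deriving non-uniqueness from a steady state that violates an inequality satisfied by approximations is due to Coron \cite{Cor}, for the harmonic map heat flow.

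\subsubsection{Self-similar solutions}
We regularize the kernel at the self-similar scale and obtain a profile by Schauder's theorem. As in \cite{Cho1,HQSZ1}, compactness comes from the distribution function of the datum. The sign condition in \eqref{eq:g} is used to control the mass in a strip along $\partial H$, which makes the localized estimate uniform.

\subsubsection{Steady vortex chains}
By \eqref{eq:formal}, no finite odd system of smooth vortices is at rest. An infinite one can be. We place vortices at the points $(0,\pm e^{-\tau k})$, $k\geq 0$, so that the drift induced by the mirror images is cancelled by the other vortices of the chain. The equilibrium conditions form a Toeplitz system, which is invertible because $\cM$ is positive. We then replace all the point vortices by smooth ones. For finitely many vortices, this type of desingularization was carried out in \cite{ADPMW}.

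\subsection{Organization of the paper}
\S\ref{s:2} studies the nonlinear term and the form $\cM$. \S\ref{s:3} constructs the homogeneous steady states. \S\ref{s:4} constructs the time-dependent self-similar solutions and completes the proof of Theorem \ref{t:SS}. \S\ref{s:5} proves the Morawetz estimate for vanishing viscosity limits. \S\ref{s:6} constructs the vortex chains and completes the proof of Theorem \ref{t:FE}. Appendix \ref{a:A} computes the symbol of the Toeplitz system.

\section{The nonlinear term under odd symmetry}\label{s:2}

We first show that $\cN$ is weakly continuous and that point singularities of steady states are removable. We then localize \eqref{eq:formal} and prove that $\cM$ is positive. From now on, \emph{odd} means odd in $x_2$ for functions on $\R^2$.

\subsection{The weak formulation}
For $\eps\ge0$, set
\[
k_\eps(z)=c_s(|z|^2+\eps^2)^{s-2},\quad K_\eps(z)=k_\eps(z)z^\perp,\quad \varkappa(z)=\min\{|z|^{2s-2},|z|^{2s-3}\},
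\]
so that $K_0=-\nabla^\perp G$. Define
\begin{align*}
\cN_\eps(\omega,\phi)&=\frac12\iint K_\eps(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))\,\omega(x)\omega(y)\,dx\,dy,\\
\cE(\omega)&=\iint\varkappa(x-y)|\omega(x)||\omega(y)|\,dx\,dy .
\end{align*}
If $\nabla\phi$ is bounded and Lipschitz, the kernel of $\cN_\eps$ is bounded by $C_\phi\varkappa(x-y)$, uniformly in $\eps$. For $\eps>0$, the function $K_\eps$ and all its derivatives belong to $X^*=L^{p_1'}\cap L^{p_2'}$, because $p_i'>2$. Hence $K_\eps*\omega$ is smooth and bounded for $\omega\in X$. Since $K_\eps(-z)=-K_\eps(z)$,
\begin{equation}\label{eq:sym}
\cN_\eps(\omega,\phi)=\int\omega\,(K_\eps*\omega)\cdot\nabla\phi\,dx,\quad \eps>0,\ \phi\in C_c^\infty .
\end{equation}

\begin{lem}\label{l:N}
We have $\cE(\omega)\le C\|\omega\|_X^2$. If $\omega_n\rightharpoonup\omega$ in $X$ and $0\le\eps_n\to0$, then $\cN_{\eps_n}(\omega_n,\phi)\to\cN(\omega,\phi)$ for all $\phi\in C_c^\infty$.
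\end{lem}

\begin{proof}
The function $\varkappa$ belongs to $L^m$ for $1-s<1/m<\min\{1,3/2-s\}$. By \eqref{eq:X}, each of the numbers $2-1/p_i-1/p_j$ lies in this range. Young's inequality gives the first claim.

The same argument shows that the regions $|x-y|<\delta$ and $|x-y|>1/\delta$ contribute $o(1)$ as $\delta\to0$, uniformly in $n$. Remove them with a continuous cutoff. The remaining kernels are continuous, have a common compact support, and converge uniformly. Since $\omega_n\otimes\omega_n\to\omega\otimes\omega$ weakly as measures on compact sets, the second claim follows.
\end{proof}

\begin{lem}[Removable singularity]\label{l:rem}
Let $\omega\in X\cap C^1(\R^2\setminus\{0\})$ satisfy $u\cdot\nabla\omega=0$ in $\R^2\setminus\{0\}$. Then $\omega$ is a steady weak solution in $\R^2$.
\end{lem}

\begin{proof}
Since $\omega$ is $C^1$ away from the origin, $K_\eps*\omega\to u$ locally uniformly there. By \eqref{eq:sym}, $\cN(\omega,\phi)=0$ for all $\phi\in C_c^\infty(\R^2\setminus\{0\})$.

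Now let $\phi\in C_c^\infty(\R^2)$, and let $\ell$ be its first-order Taylor polynomial at $0$. Let $\zeta\in C_c^\infty$ equal $1$ near $0$, and put $\zeta_R=\zeta(\cdot/R)$. The function $\phi-(\phi-\ell)\zeta_\delta-\ell\zeta_R$ vanishes near $0$. Therefore
\[
\cN(\omega,\phi)=\cN(\omega,(\phi-\ell)\zeta_\delta)+\cN(\omega,\ell\zeta_R).
\]
The gradients of the two test functions on the right are bounded and Lipschitz, uniformly in $\delta\le1\le R$. They converge pointwise to constants as $\delta\to0$ and $R\to\infty$. Both terms tend to zero by dominated convergence.
\end{proof}

\subsection{The half-plane identity}
For a function $f$ on $H$, set
\[
\cM_\eps(f)=\int_H\int_H(x_2+y_2)\,k_\eps(x-\bar y)f(x)f(y)\,dx\,dy .
\]

\begin{lem}\label{l:half}
Let $\phi\in C^1(\overline H)$ have a bounded Lipschitz gradient, and assume that $\partial_1\phi=h^2$ with $h$ bounded and Lipschitz. Let $\omega\in X$ be odd with $\omega\nabla\phi\in L^1(H)$. Then, for all $\eps>0$,
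\[
\Big|\int_H\omega\,(K_\eps*\omega)\cdot\nabla\phi\,dx-\cM_\eps(h\omega)\Big|\le C_\phi\,\cE(\omega),
\]
where $C_\phi$ is independent of $\eps$.
\end{lem}

\begin{proof}
By oddness,
\[
(K_\eps*\omega)(x)=\int_HK_\eps(x-y)\omega(y)\,dy+\int_Hk_\eps(x-\bar y)\,(x_2+y_2,\ y_1-x_1)\,\omega(y)\,dy .
\]
The double integrals below converge absolutely, since $|K_\eps|*|\omega|$ is bounded. We symmetrize in $x$ and $y$. The first term gives a kernel bounded by $C_\phi\varkappa(x-y)$. The second gives the kernel
\[
\frac12k_\eps(x-\bar y)\Big[(x_2+y_2)\big(h(x)^2+h(y)^2\big)-(x_1-y_1)\big(\partial_2\phi(x)-\partial_2\phi(y)\big)\Big].
\]
Write $h(x)^2+h(y)^2=2h(x)h(y)+(h(x)-h(y))^2$. The term $2h(x)h(y)$ produces $\cM_\eps(h\omega)$. The remaining terms are bounded by
\[
C_\phi|x-\bar y|^{2s-3}\min\{|x-y|,1\}\le C_\phi\varkappa(x-y),
\]
because $|x-\bar y|\ge|x-y|$ for $x,y\in H$.
\end{proof}

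\subsection{Reflection positivity}
For $f\in L^1(H)$, set
\begin{align*}
\tilde f(\xi,\lambda)&=\int_He^{-i\xi x_1-\lambda x_2}f(x)\,dx,\\
\cQ(f)&=\frac{\sin\pi s}{4\pi^2}\int_\R\int_0^\infty\big|\tilde f\big(\xi,\sqrt{\xi^2+m}\big)\big|^2\,\frac{dm}{m^{s}}\,d\xi\in[0,\infty].
\end{align*}
Clearly $\cQ^{1/2}$ satisfies the triangle inequality.

\begin{lem}\label{l:RP}
Let $f\in L^1(H)$ be real-valued.
\begin{itemize}
\item[(i)] If $|f(x)|\le Cx_2$, then $\lim_{\eps\to0}\cM_\eps(f)=\cM_0(f)=\cQ(f)<\infty$.
\item[(ii)] If $f\ge0$, then $\cM_0(f)\le\cQ(f)$.
\end{itemize}
\end{lem}

\begin{proof}
We have $(-\Delta)^{-s}=\pi^{-1}\sin(\pi s)\int_0^\infty m^{-s}(m-\Delta)^{-1}dm$. The Fourier transform in $z_1$ of the kernel of $(m-\Delta)^{-1}$ is $e^{-\lambda|z_2|}/(2\lambda)$, where $\lambda=\sqrt{\xi^2+m}$. Hence, for $z_2>0$,
\[
z_2k_0(z)=-\partial_2G(z)=\frac{\sin\pi s}{4\pi^2}\int_\R\int_0^\infty e^{i\xi z_1-\lambda z_2}\,\frac{dm}{m^s}\,d\xi .
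\]
Take $z=x-\bar y+(0,\delta)$ with $\delta>0$. Fubini's theorem gives
\[
\int_H\int_Hz_2k_0(z)f(x)f(y)\,dx\,dy=\frac{\sin\pi s}{4\pi^2}\int_\R\int_0^\infty e^{-\delta\lambda}|\tilde f(\xi,\lambda)|^2\,\frac{dm}{m^s}\,d\xi .
\]
As $\delta\to0$, the right side increases to $\cQ(f)$. Fatou's lemma gives (ii).

In case (i), $|f(y)|\le C|x-\bar y|$, so $\int_H|x-\bar y|^{2s-3}|f(y)|\,dy$ is bounded in $x$. Dominated convergence then applies both as $\delta\to0$ and as $\eps\to0$.
\end{proof}

\section{Homogeneous steady states}\label{s:3}

The existence theorem in \cite{AGJ} does not record the sign of the profile. We obtain a non-negative solution to the same semilinear equation by a dual variational argument.

\begin{prop}\label{p:hom}
Let $\max\{0,1/2-s\}<\beta<2-2s$. There is a profile $g$ satisfying \eqref{eq:g} such that $\bar\omega=r^{-a}g(\theta)$ and $\bar\psi=G*\bar\omega$ are $C^1$ away from the origin and satisfy $\bar\omega=\bar\psi|\bar\psi|^{2s/\beta}$.
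\end{prop}

\begin{proof}
Since $2s<a<2$, we have $G*(r^{-a}g)=r^{-\beta}(\mathsf k*g)(\theta)$, where
\[
\mathsf k(\theta)=C(s)\int_0^\infty\frac{\rho^{1-a}\,d\rho}{(1+\rho^2-2\rho\cos\theta)^{1-s}} .
\]
This kernel is even and strictly decreasing on $(0,\pi)$. Estimating the integral near $\rho=1$ shows that, as $\theta\to 0$, it is $O(|\theta|^{2s-1})$ for $s<1/2$ and $O(|\log|\theta||)$ for $s\ge1/2$; cf.\ \cite[\S4.3]{AGJ}.

Put $\vartheta=1+2s/\beta$. The condition $\beta>1/2-s$ implies that $\mathsf k\in L^m(\T)$ for some finite $m>(\vartheta+1)/2$. By Young's inequality and approximation of $\mathsf k$ by trigonometric polynomials, convolution with $\mathsf k$ is compact from $L^{1+1/\vartheta}$ to $L^{\vartheta+1}$. Therefore the functional
\[
\int_\T g\,(\mathsf k*g)\,d\theta=2\int_0^\pi\int_0^\pi\big[\mathsf k(\theta-\theta')-\mathsf k(\theta+\theta')\big]g(\theta)g(\theta')\,d\theta\,d\theta'
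\]
attains its maximum over odd $g$ with $\|g\|_{L^{1+1/\vartheta}}\le1$. The bracket is positive. So the maximum is positive, and we may take $g\ge0$ on $(0,\pi)$. After we multiply $g$ by a positive constant, the Euler--Lagrange equation reads
\[
g=w|w|^{\vartheta-1},\quad w=\mathsf k*g\in L^{\vartheta+1}(\T).
\]

Suppose that $w\in L^t$ with $t\ge\vartheta+1$. Then Young's inequality gives $w\in L^{t_1}$, where $1/t_1=\max\{0,\vartheta/t+1/m-1\}$. Moreover,
\[
\frac\vartheta t+\frac1m-1\le\frac1t-\Big(\frac2{\vartheta+1}-\frac1m\Big).
\]
Thus $w$ is bounded after finitely many steps. The map $t\mapsto t|t|^{\vartheta-1}$ is $C^1$. Iterating the interior estimates for the Riesz potential \cite[Propositions 2.8 and 2.9]{Sil} shows that $\bar\psi$ and $\bar\omega$ are $C^1$ away from the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:SS} (Existence)]
The assumption on $\beta$ is equivalent to $\max\{1,2s\}<a<1+s$. It implies the hypothesis of Proposition \ref{p:hom}. It also allows us to choose exponents in \eqref{eq:X} with
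\begin{equation}\label{eq:pq}
p_1<2/a<p_2 .
\end{equation}
Then $\bar\omega\in L^{2/a,\infty}\subset X$. Since $\bar\omega$ is a function of $\bar\psi$, Lemma \ref{l:rem} shows that it is a steady weak solution.
\end{proof}

\section{Self-similar solutions}\label{s:4}

We fix $\beta$ as in Theorem \ref{t:SS}, a function $\bar\omega$ satisfying \eqref{eq:H} and \eqref{eq:g}, and a space $X$ satisfying \eqref{eq:pq}. We construct a self-similar solution with datum $\bar\omega$ that obeys the Morawetz estimate. By \eqref{eq:g}, $|\bar\omega(x)|\le C|x_2||x|^{-a-1}$. Hence $\bar\omega$ is integrable on every horizontal strip.

\subsection{The regularized problem}
Choose $M$ such that $\Omega=\bar\omega$ satisfies
\begin{equation}\label{eq:Lor}
\int_A|\Omega|\,dx\le M|A|^{1-a/2}\quad\text{for all measurable }A\subset\R^2 .
\end{equation}
Let $\cK$ be the set of odd functions $\Omega$ that are non-negative in $H$ and satisfy \eqref{eq:Lor}. It is a closed, bounded, convex subset of the separable reflexive space $X$. So it is compact and metrizable in the weak topology.

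\begin{prop}\label{p:reg}
For every $\eps>0$ there is $\Omega^\eps\in\cK$ with the following properties. Define $\omega^\eps$ from $\Omega^\eps$ by \eqref{eq:SS}, and set $u^\eps(t)=K_{\eps t^\mu}*\omega^\eps(t)$. Then $\omega^\eps(t)$ is equimeasurable with $\bar\omega$ and integrable on horizontal strips. Moreover,
\begin{equation}\label{eq:reg}
\int_D\phi\,\omega^\eps(t)\,dx-\int_D\phi\,\bar\omega\,dx=\int_0^t\int_D\omega^\eps u^\eps\cdot\nabla\phi\,dx\,dt'
\end{equation}
for $D=H$ or $D=\R^2$, and for all $\phi\in C^1_b(\overline D)$ supported in a horizontal strip.
\end{prop}

\begin{proof}
For $\Omega\in\cK$, put $U=K_\eps*\Omega$ and $u(x,t)=t^{\mu-1}U(x/t^\mu)$. The field $U$ is divergence-free. It is bounded together with its derivatives, uniformly in $\Omega\in\cK$. Its first component is even in $x_2$ and its second is odd.

Let $\Phi(t';x,t)$ be the position at time $t'>0$ of the particle located at $x$ at time $t$. Since $|u|\le C_\eps t^{\mu-1}$, the limit
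\[
Y(x,t)=\lim_{t'\to0}\Phi(t';x,t)
\]
exists, uniformly in $x$ and $\Omega$, and $|Y(x,t)-x|\le C_\eps t^\mu$. The map $Y(\cdot,t)$ is continuous, commutes with the reflection, and sends $H$ into $\overline H$. Passing to the limit in $\int f(\Phi(t';x,t))\,dx=\int f\,dx$ for $f\in C_c$ shows that it preserves Lebesgue measure. It also satisfies $Y(\lambda x,\lambda^{1/\mu}t)=\lambda Y(x,t)$.

Consequently $\omega(x,t)=\bar\omega(Y(x,t))$ has the form \eqref{eq:SS}. Its profile $\mathcal T\Omega=\omega(\cdot,1)$ is equimeasurable with $\bar\omega$ and belongs to $\cK$.

Suppose that $\Omega_n\rightharpoonup\Omega$ in $\cK$. Then $U_n\to U$ locally uniformly, and hence $Y_n(\cdot,1)\to Y(\cdot,1)$ pointwise. The function $\bar\omega$ is continuous away from $0$, and the set $\{Y(\cdot,1)=0\}$ is null. Thus $\mathcal T\Omega_n\to\mathcal T\Omega$ a.e., and therefore weakly in $X$. By the Schauder--Tychonoff theorem, $\mathcal T$ has a fixed point $\Omega^\eps$. For this fixed point, scaling gives $u=u^\eps$.

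The bound on $Y(x,t)-x$ shows that $\omega^\eps(t)$ is integrable on strips, locally uniformly in $t\geq 0$. The function $\omega^\eps$ is transported by a smooth measure-preserving flow that leaves $D$ invariant. This gives \eqref{eq:reg} with the initial time replaced by any $t_0>0$. Finally, replacing $\phi(x)$ by $\phi(Y(x,t_0))$ shows that
\[
\int_D\phi\,\omega^\eps(t_0)\,dx=\int_D\phi\,\bar\omega\,dx+O(t_0^\mu).
\]
Letting $t_0\to0$ proves \eqref{eq:reg}.
\end{proof}

\subsection{The Morawetz estimate}
Let $\chi$ be a smooth function with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. In this section we put
\[
h(x)=\chi(x_2)(1+x_1^2)^{-1/2}.
\]

\begin{prop}\label{p:MorSS}
There is a constant $C$, independent of $\eps$, such that
\[
\int_0^1\cM_{\eps t^\mu}(h\omega^\eps(t))\,dt\le C .
\]
\end{prop}

\begin{proof}
By equimeasurability and Lemma \ref{l:N}, $\cE(\omega^\eps(t))\le C$ for all $\eps$ and $t$. We apply \eqref{eq:reg} on $H$ and Lemma \ref{l:half} twice. First take $\phi=\chi(x_2)^2$. Since $\partial_1\phi=0$, we get
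\[
\int_H\chi^2\omega^\eps(1)\,dx\le\int_H\chi^2\bar\omega\,dx+C .
\]
Next take $\phi=\chi(x_2)^2\arctan x_1$, for which $\partial_1\phi=h^2$. Since $\omega^\eps\ge0$ in $H$,
\[
\int_0^1\cM_{\eps t^\mu}(h\omega^\eps(t))\,dt\le\frac\pi2\int_H\chi^2\big(\omega^\eps(1)+\bar\omega\big)\,dx+C .
\]
Combining the two inequalities proves the claim.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{t:SS} (Non-uniqueness)]
Along a sequence $\eps\to0$, we have $\Omega^\eps\rightharpoonup\Omega\in\cK$. Define $\omega$ by \eqref{eq:SS} for $t>0$, and put $\omega(0)=\bar\omega$. Then $\omega^\eps(t)\rightharpoonup\omega(t)\in\cK$ for every $t>0$. By \eqref{eq:reg}, \eqref{eq:sym}, Lemma \ref{l:N}, and dominated convergence in time, $\omega$ satisfies \eqref{eq:weak}. In particular, it is weakly continuous and is a weak solution.

We show that $\omega$ is not steady. Let $\zeta\in C_c(H)$ with $0\le\zeta\le1$. All kernels and functions involved are non-negative. Hence
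\[
\cM_{\eps t^\mu}(h\omega^\eps(t))\ge\cM_{\eps t^\mu}(\zeta h\omega^\eps(t))\to\cM_0(\zeta h\omega(t)).
\]
Let $\zeta$ increase to $1$. Fatou's lemma and Proposition \ref{p:MorSS} give
\begin{equation}\label{eq:fin}
\int_0^1\cM_0(h\omega(t))\,dt<\infty .
\end{equation}
On the other hand, let $A_j=\{x\in H:2^{-j-1}<|x|<2^{-j}\}$ for $j\ge0$. We have $h\ge1/2$ on $A_j$. By homogeneity,
\[
\cM_0(h\bar\omega)\ge\frac14\sum_{j\ge0}\cM_0(1_{A_j}\bar\omega)=\frac14\cM_0(1_{A_0}\bar\omega)\sum_{j\ge0}2^{j(2a-1-2s)}=\infty,
\]
because $2a>1+2s$. If $\omega(t)=\bar\omega$ for one $t>0$, then the same holds for all $t$ by self-similarity. This contradicts \eqref{eq:fin}.

It remains to prove the strong convergence as $t\to0$. Let $\Theta$ be the even, strictly convex function with $\Theta(0)=0$ and $\Theta'(\rho)=\min\{\rho^{p_1-1},\rho^{p_2-1}\}$ for $\rho>0$. By \eqref{eq:pq}, $\Theta(\bar\omega)\in L^1$ and $\Theta'(\bar\omega)\in X^*$. Equimeasurability and lower semicontinuity give $\int\Theta(\omega(t))\,dx\le\int\Theta(\bar\omega)\,dx$. Therefore
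\[
\int\big[\Theta(\omega(t))-\Theta(\bar\omega)-\Theta'(\bar\omega)(\omega(t)-\bar\omega)\big]dx\le-\int\Theta'(\bar\omega)(\omega(t)-\bar\omega)\,dx\to0 .
\]
The integrand on the left is non-negative and vanishes only where $\omega(t)=\bar\omega$. So $\omega(t)\to\bar\omega$ locally in measure. The bound \eqref{eq:Lor} upgrades this to convergence in $L^p_{\rm loc}$ for $p<2/a$.
\end{proof}

\section{Vanishing viscosity limits}\label{s:5}

We now prove the Morawetz estimate for integrable data of arbitrary sign. In this section and the next, we put
\[
h(x)=(1+x_1^2)^{-1/2}.
\]

\subsection{The viscous equations}
For $0<\nu\le1$ and data in $C_c^\infty$, consider
\begin{equation}\label{eq:visc}
\omega_t+u\cdot\nabla\omega=\nu\Delta\omega,\quad u=-\nabla^\perp(-\Delta)^{-s}\omega .
\end{equation}
This problem is subcritical and has a unique global smooth solution. We recall the reason. The nonlinearity loses fewer than two derivatives, so Duhamel's formula gives local solutions in $H^k\cap L^1$. All $L^q$ norms of $\omega$ are non-increasing. Moreover,
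\[
\|u\|_{L^\infty}\lesssim\|\omega\|_{L^1}+\|\omega\|_{C^{1-s}},\quad \|u\|_{H^k}\lesssim\|\omega\|_{L^1}+\|\omega\|_{H^{k+1-s}} .
\]
For $k>1/s$, the product and interpolation inequalities then give $\|u\omega\|_{H^k}\le C(1+\|\omega\|_{H^{k+1}})^{\alpha}$ with some $\alpha<1$. Here $C$ depends only on $k$ and the $L^1\cap L^\infty$ norm of the datum. Thus the $H^k$ energy estimate closes for all times. The energy $\|\omega\|_{\dot H^{-s}}^2$ is non-increasing, and oddness is preserved.

\subsection{The Morawetz estimate}

\begin{thm}\label{t:visc}
Let $2/(1+s)<p<\infty$. Let $\omega^\nu$ solve \eqref{eq:visc} with odd data in $C_c^\infty$ that converge to $\omega_0$ in $L^1\cap L^p$. Then every sequence $\nu\to0$ has a subsequence along which $\omega^\nu(t)\rightharpoonup\omega(t)$ in $L^p$ for all $t\ge0$. Every such limit is a weak solution with datum $\omega_0$. It satisfies \eqref{eq:adm} and
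\begin{equation}\label{eq:Mor}
\int_0^T\cQ(h\omega(t))\,dt\le C(1+T),\quad T>0 .
\end{equation}
\end{thm}

\begin{proof}
The solutions are bounded in $L^1\cap L^p$, and hence in a space $X$ as in \eqref{eq:X}. By Lemma \ref{l:N}, the functions $t\mapsto\int\phi\,\omega^\nu(t)\,dx$ are uniformly Lipschitz for each $\phi\in C_c^\infty$. This gives a convergent subsequence. Lemma \ref{l:N} then gives \eqref{eq:weak}, and lower semicontinuity gives \eqref{eq:adm}.

To prove \eqref{eq:Mor}, we must control the viscous flux through $\partial H$. Write $\omega^\nu=\omega_+-\omega_-$, where $\omega_\pm$ solve the linear equation
\[
\partial_t\omega_\pm+u^\nu\cdot\nabla\omega_\pm=\nu\Delta\omega_\pm .
\]
Their data are the odd extensions of the positive and negative parts of $\omega^\nu(0)|_H$. These solutions are odd. By the maximum principle they are non-negative in $H$, so $\partial_2\omega_\pm\ge0$ on $\partial H$. For $\phi=\phi(x_1)\in C_c^\infty(\R)$, integration by parts gives
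\begin{equation}\label{eq:flux}
\Big[\int_H\phi\,\omega_\pm\,dx\Big]_0^T+\nu\int_0^T\!\!\int_{\partial H}\phi\,\partial_2\omega_\pm\,dx_1\,dt=\int_0^T\!\!\int_H\omega_\pm\big(u^\nu\cdot\nabla\phi+\nu\Delta\phi\big)\,dx\,dt .
\end{equation}
Letting $\phi$ increase to $1$, we find
\[
\nu\int_0^T\!\!\int_{\partial H}\partial_2\omega_\pm\,dx_1\,dt\le\|\omega_\pm(0)\|_{L^1(H)} .
\]
Consequently \eqref{eq:flux} extends to $\phi=\arctan x_1$. Subtracting the two identities yields
\[
\Big|\int_0^T\!\!\int_H\omega^\nu u^\nu\cdot\nabla\phi\,dx\,dt\Big|\le C(1+T)\|\omega^\nu(0)\|_{L^1}.
\]

We have $\partial_1\phi=h^2$. Apply Lemma \ref{l:half} to $\omega^\nu(t)$ and let $\eps\to0$. Since $\omega^\nu(t)$ is odd and Lipschitz, Lemma \ref{l:RP}(i) applies. We obtain
\[
\cQ(h\omega^\nu(t))\le\int_H\omega^\nu u^\nu\cdot\nabla\phi\,dx+C .
\]
Thus \eqref{eq:Mor} holds for $\omega^\nu$, uniformly in $\nu$.

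For $\lambda>0$, the function $he^{-i\xi x_1-\lambda x_2}$ belongs to $L^{p'}(H)$. So the transform of $h\omega^\nu(t)$ converges pointwise to that of $h\omega(t)$. Fatou's lemma in $(\xi,m,t)$ gives \eqref{eq:Mor} for the limit.
\end{proof}

\section{Steady vortex chains}\label{s:6}

We construct a compactly supported, odd, steady weak solution with $\cQ(h\bar\omega)=\infty$. Put $b=3-2s\in(1,3)$. Given $2/(1+s)<p<p_*(s)$, we fix $\sigma_1$ such that
\begin{equation}\label{eq:sigma1}
\max\Big\{0,s-\frac12\Big\}<\sigma_1<\frac12,\qquad \frac b2-\sigma_1>\Big(1+\frac{\sigma_1}2\Big)\Big(2-\frac2p\Big).
\end{equation}
This is possible because the last inequality becomes an equality for $\sigma_1=\max\{0,s-1/2\}$ and $p=p_*(s)$.

\subsection{Point vortices}
Let $\tau>0$, $d_k=e^{-\tau k}$, and $P_k=(0,d_k)$. Place a point vortex of strength $\Gamma_k=d_k^{b/2}\gamma_k$ at $P_k$, and one of strength $-\Gamma_k$ at $\bar P_k$. The velocity at $P_k$ is horizontal and equals
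\begin{equation}\label{eq:pv}
\sum_{j\ne k}\Gamma_j\partial_2G(P_k-P_j)-\sum_j\Gamma_j\partial_2G(P_k-\bar P_j)=c_sd_k^{-b/2}\sum_jL_{j-k}\gamma_j .
\end{equation}
Here $L_n=B_n-A_n$, with $A_0=0$ and
\begin{equation}\label{eq:AB}
B_n=\Big(2\cosh\frac{\tau n}2\Big)^{-b},\quad A_n=\operatorname{sgn}(n)\Big|2\sinh\frac{\tau n}2\Big|^{-b}.
\end{equation}
By Lemma \ref{l:symbol}, we can fix $\tau>0$ and $0<\sigma<\sigma_1$ such that
\begin{equation}\label{eq:root}
\sum_{n\in\Z}L_ne^{\sigma\tau n}=0 .
\end{equation}
All constants below may depend on $s$, $\sigma_1$, $\sigma$, and $\tau$.

For $J\subset\Z$, let $\mathsf L_J$ be the matrix $(L_{j-k})_{k,j\in J}$. It is bounded on $\ell^2(J)$, since $|L_n|\le Ce^{-b\tau|n|/2}$. The sequence $A_n$ is odd, and the symbol of $B_n$ is positive by Lemma \ref{l:symbol}. Hence $\langle\mathsf L_J\gamma,\gamma\rangle\ge c\|\gamma\|_{\ell^2}^2$. By the Lax--Milgram lemma, $\mathsf L_J$ is invertible on $\ell^2(J)$.

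\begin{prop}\label{p:pv}
There are a cofinite set $J\subset\{0,1,2,\dots\}$ and non-zero real numbers $\gamma_k^*$, $k\in J$, such that $(\gamma_k^*-d_k^{-\sigma})_{k\in J}\in\ell^2(J)$ and
\[
\sum_{j\in J}L_{j-k}\gamma_j^*=0,\quad k\in J .
\]
\end{prop}

\begin{proof}
By \eqref{eq:root}, for $k\ge0$,
\[
\sum_{j\ge0}L_{j-k}d_j^{-\sigma}=-\sum_{j<0}L_{j-k}d_j^{-\sigma}=O(e^{-b\tau k/2}).
\]
The right side is in $\ell^2$. So we can add an $\ell^2$ sequence to $(d_k^{-\sigma})_{k\ge0}$ and obtain a solution $\gamma^*$ of the system on $\{k\ge0\}$. Since $d_k^{-\sigma}\to\infty$, only finitely many $\gamma_k^*$ vanish. We discard those indices.
\end{proof}

\subsection{A vortex in a weak external field}
Let $D_\rho$ be the open disk of radius $\rho$ about the origin. Let $\cC$ be the space of continuous functions on $\overline{D_2}$ that are even in $y_1$, with the supremum norm. We extend its elements by zero when forming convolutions. Define
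\[
\Omega_*(y)=c\exp\Big(-\frac1{1-|y|^2}\Big)\quad\text{in }D_1,\qquad \Omega_*=0\quad\text{elsewhere},
\]
where $c$ is chosen so that $\int\Omega_*\,dy=1$.

\begin{lem}\label{l:core}
There is a continuous map $E\mapsto\Omega[E]$, from a neighborhood of $0$ in $\cC$ into $\cC$, with $\|\Omega[E]-\Omega_*\|_\cC\le C\|E\|_\cC$. The function $\Omega[E]$ is non-negative and supported in $\overline{D_{3/2}}$. It satisfies
\begin{equation}\label{eq:core}
\Omega[E]=F\big(G*\Omega[E]+E-Wy_2\big)\quad\text{in }D_2
\end{equation}
for some $F\in C^\infty(\R)$ and $W\in\R$ depending on $E$.
\end{lem}

\begin{proof}
\emph{Step 1: The radial solution.} For $m\ge0$, write $G*(v(r)e^{\pm im\theta})=(G_mv)(r)e^{\pm im\theta}$. Representing $G$ by the heat kernel shows that $G_m$ has the following symmetric kernel with respect to $\rho\,d\rho$:
\[
\frac{1}{2\Gamma(s)}\int_0^\infty t^{s-2}e^{-(r^2+\rho^2)/4t}I_m\Big(\frac{r\rho}{2t}\Big)dt .
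\]
The modified Bessel functions satisfy $I_1>I_m>0$ on $(0,\infty)$ for $m\ge2$. The kernels therefore satisfy $G_1>G_m>0$.

Put $\Psi_*=G*\Omega_*$. This function is smooth and radial, and $\Psi_*'=G_1\Omega_*'<0$ for $r>0$. Also $\Delta\Psi_*(0)=-\int G'(|y|)\Omega_*'(|y|)\,dy<0$. Both $\Omega_*$ and $\Psi_*$ are smooth functions of $r^2$. It follows that $\Omega_*=F_*(\Psi_*)$ for some $F_*\in C^\infty(\R)$ that vanishes on $(-\infty,\Psi_*(1)]$ and is positive elsewhere. The function
\[
Q=F_*'(\Psi_*)=\Omega_*'/\Psi_*'
\]
is positive in $D_1$ and zero outside.

\emph{Step 2: The kernel of the linearization.} The operator $\mathcal Av=v-Q\,G*v$ on $\cC$ is a compact perturbation of the identity. We claim that
\begin{equation}\label{eq:ker}
v\in\ker\mathcal A\quad\Longrightarrow\quad v=v_0+c\,\partial_2\Omega_*\quad\text{with $v_0$ radial and $c\in\R$}.
\end{equation}
Let $v_m=QG_mv_m$ be the real or imaginary part of an angular Fourier coefficient of $v$, of order $m\ge1$. Put $v_*=-\Omega_*'$. Then $v_*>0$ on $(0,1)$ and $QG_1v_*=v_*$. Integrating against $r\,dr$, we get
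\[
\int|v_m|\,G_1v_*=\int v_*|G_mv_m|\le\int v_*\,G_m|v_m|=\int|v_m|\,G_mv_* .
\]
For $m\ge2$ this forces $v_m=0$. For $m=1$, equality holds, so no real solution changes sign. The solutions for $m=1$ are therefore the multiples of $v_*$. Evenness in $y_1$ now gives \eqref{eq:ker}.

\emph{Step 3: A complement of the range.} For $v\in\ker\mathcal A$, the functional $f\mapsto\int_{D_2}f\,(G*v)\,dy$ annihilates the range of $\mathcal A$. It vanishes identically only if $v=0$. Since $\mathcal A$ has index zero, every functional annihilating the range has this form.

Suppose that such a functional also annihilates $Qy_2$ and all functions $f(\Psi_*)$ with $f\in C_c^\infty((\Psi_*(1),\Psi_*(0)))$. The first condition and \eqref{eq:ker} give $0=\int y_2v\,dy=-c$. So $v$ is radial. The second condition gives $G*v=0$ in $D_1$, and hence $v=Q\,G*v=0$. Thus there are finitely many such $f_i$ for which $Qy_2$, the functions $f_i(\Psi_*)$, and the range of $\mathcal A$ span $\cC$.

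\emph{Step 4: The implicit function theorem.} Consider the $C^1$ map
\[
(\Omega,W,(t_i),E)\mapsto\Omega-\Big(F_*+\sum_it_if_i\Big)(G*\Omega+E-Wy_2)\in\cC .
\]
It vanishes at $(\Omega_*,0,0,0)$. By Step 3, its derivative in $(\Omega,W,(t_i))$ at this point is surjective, and the kernel is finite-dimensional. Restricting to a complement of the kernel, we obtain a $C^1$ family of zeros parametrized by $E$.

For small $E$, the function $F=F_*+\sum_it_if_i$ is non-negative. Its argument in \eqref{eq:core} is less than $\Psi_*(1)$ for $3/2\le|y|\le2$. This gives the sign and the support of $\Omega[E]$.
\end{proof}

\subsection{Desingularization}

\begin{prop}\label{p:chain}
There is a compactly supported, odd, steady weak solution $\bar\omega\in L^p(\R^2)\cap C^\infty(\R^2\setminus\{0\})$ with $\cQ(h\bar\omega)=\infty$.
\end{prop}

\begin{proof}
\emph{Step 1: The ansatz.} For small $\eps>0$, put
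\[
\eta_k=\eps d_k^{\sigma_1/2},\quad r_k=\eta_kd_k .
\]
Let $\mathcal S$ be the set of sequences $(\gamma_k,\Omega_k)_{k\in J}$ in $\R\times\cC$ such that
\[
\|\gamma-\gamma^*\|_{\ell^2(J)}\le\eps,\qquad \|\Omega_k-\Omega_*\|_\cC\le\eta_k\quad(k\in J).
\]
It is a closed convex subset of the Fr\'echet space $(\R\times\cC)^J$. For small $\eps$, we have $|\gamma_k|\simeq d_k^{-\sigma}$ on $\mathcal S$. The constants here and below are independent of $\eps$.

Given an element of $\mathcal S$, set $\Gamma_k=d_k^{b/2}\gamma_k$ and $m_k=\int\Omega_k\,dy=1+O(\eta_k)$. Define
\begin{gather*}
\omega_k(x)=\frac{\Gamma_k}{m_kr_k^2}\,\Omega_k\Big(\frac{x-P_k}{r_k}\Big),\\
\bar\omega(x)=\sum_{k\in J}\big(\omega_k(x)-\omega_k(\bar x)\big),\qquad \psi_k=G*(\bar\omega-\omega_k).
\end{gather*}
For small $\eps$, the distance from the disk $P_k+r_kD_2$ to any other disk $P_j+r_jD_2$ or $\bar P_j+r_jD_2$ is at least $c\max\{d_j,d_k\}$. So $\psi_k$ is smooth near the $k$-th disk. Define
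\[
E_k(y)=\frac{m_kr_k^{2-2s}}{\Gamma_k}\big(\psi_k(P_k+r_ky)-\psi_k(P_k)\big),\qquad V_k=\frac{d_k^{b/2}}{c_s\Gamma_k}\int\omega_k\,\partial_2\psi_k\,dx .
\]
Then $E_k\in\cC$, and the stream function $\bar\psi=G*\bar\omega$ satisfies
\begin{equation}\label{eq:loc}
\bar\psi(P_k+r_ky)=\psi_k(P_k)+\frac{\Gamma_kr_k^{2s-2}}{m_k}\,(G*\Omega_k+E_k)(y),\quad y\in D_2 .
\end{equation}

\emph{Step 2: Estimates.} We use the identity
\[
(d_jd_k)^{b/2}\max\{d_j,d_k\}^{-b}=e^{-b\tau|j-k|/2}
\]
and the inequalities $0<\sigma<\sigma_1<b/2$. On the $k$-th disk,
\[
|\nabla\psi_k|\le Cd_k^{-b/2}\sum_je^{-b\tau|j-k|/2}d_j^{-\sigma}\le C|\Gamma_k|d_k^{-b}.
\]
Since $b=3-2s$, this gives
\begin{equation}\label{eq:E}
\|E_k\|_{C^1(\overline{D_2})}\le C\eta_k^b .
\end{equation}

The function $\omega_j/\Gamma_j$ has integral one and bounded $L^1$ norm. Because $\Omega_*$ is radial, its first moment about $P_j$ is $O(r_j\eta_j)=O(d_j\eta_j^2)$. Expand $\partial_2G$ to second order about $P_k-P_j$ and $P_k-\bar P_j$. By \eqref{eq:pv}, we obtain $V_k=\sum_{j\in J}L_{j-k}\gamma_j+R_k$, where
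\begin{equation}\label{eq:R}
|R_k|\le C\sum_je^{-b\tau|j-k|/2}\max\{\eta_j,\eta_k\}^2d_j^{-\sigma}\le C\eps^2d_k^{\sigma_1-\sigma}.
\end{equation}
In particular, $\|R\|_{\ell^2}\le C\eps^2$.

\emph{Step 3: The fixed point.} Consider the map
\[
(\gamma,(\Omega_k))\mapsto\big(\gamma^*-\mathsf L_J^{-1}R,\ (\Omega[E_k])\big).
\]
By \eqref{eq:E}, \eqref{eq:R}, Lemma \ref{l:core}, and $b>1$, it sends $\mathcal S$ into itself for small $\eps$. The series defining $E_k$ and $R_k$ converge uniformly on $\mathcal S$. Together with \eqref{eq:R}, this shows that the map is continuous. By \eqref{eq:E} and the Arzel\`a--Ascoli theorem, its image is relatively compact. The Schauder--Tychonoff theorem gives a fixed point. At this point $V_k=0$ by Proposition \ref{p:pv}, and
\[
\Omega_k=F_k(G*\Omega_k+E_k-W_ky_2)\quad\text{in }D_2,\quad k\in J.
\]

\emph{Step 4: The fixed point is steady.} The functions $F_k$ and $E_k$ are smooth, and $\Omega_k$ has compact support in $D_2$. Iterating the Schauder estimates for $G*$ shows that $\Omega_k$ is smooth. A primitive of $F_k$, composed with $G*\Omega_k+E_k-W_ky_2$, is constant near $\partial D_2$. Therefore
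\[
0=\int\Omega_k\,\partial_2(G*\Omega_k+E_k-W_ky_2)\,dy=\int\Omega_k\,\partial_2E_k\,dy-W_km_k .
\]
Here we used $\int\Omega_k\,\partial_2(G*\Omega_k)\,dy=0$. The remaining integral is a multiple of $V_k$, so $W_k=0$.

By \eqref{eq:loc}, $\bar\omega$ is a function of $\bar\psi$ on each disk. By oddness, the same holds on the reflected disks. Thus $\bar\omega$ is smooth and satisfies $u\cdot\nabla\bar\omega=0$ in $\R^2\setminus\{0\}$. Furthermore,
\[
\|\omega_k\|_{L^p}\le C|\Gamma_k|r_k^{2/p-2}\le C_\eps\,d_k^{\,b/2-\sigma-(1+\sigma_1/2)(2-2/p)},
\]
and the exponent is positive by \eqref{eq:sigma1}. Hence $\bar\omega\in L^p$. By Lemma \ref{l:rem}, it is a steady weak solution.

\emph{Step 5: Divergence of the Morawetz functional.} There is $k_0$ such that $k\in J$ and $\gamma_k>0$ for all $k\ge k_0$. On $H$, write $h\bar\omega=f_0+f_1$ with $f_1=h\sum_{k\ge k_0}\omega_k\ge0$. The function $f_0$ is bounded and has compact support in $H$. So $\cQ(f_0)<\infty$ by Lemma \ref{l:RP}(i). By Lemma \ref{l:RP}(ii),
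\[
\cQ(f_1)\ge\sum_{k\ge k_0}\cM_0(h\omega_k)\ge c\sum_{k\ge k_0}\Gamma_k^2d_k^{-b}=c\sum_{k\ge k_0}\gamma_k^2=\infty .
\]
The triangle inequality for $\cQ^{1/2}$ gives $\cQ(h\bar\omega)=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:FE}]
Take $\bar\omega$ from Proposition \ref{p:chain}. Odd approximations in $C_c^\infty$ are obtained by mollification. Theorem \ref{t:visc} provides the convergent subsequences in (ii). Every limit $\omega$ is a weak solution with datum $\bar\omega$ and satisfies \eqref{eq:adm}. Weak continuity, \eqref{eq:adm}, and the uniform convexity of $L^p$ give $\omega(t)\to\bar\omega$ in $L^p$ as $t\to0$. By \eqref{eq:Mor}, $\cQ(h\omega(t))<\infty$ for a.e.\ $t$, whereas $\cQ(h\bar\omega)=\infty$. Hence $\omega(t)\ne\bar\omega$ for a.e.\ $t>0$. This proves (i) and (ii).
\end{proof}

\appendix

\section{The symbol of the vortex chain}\label{a:A}

We prove the two facts about the sequences \eqref{eq:AB} that were used in \S\ref{s:6}.

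\begin{lem}\label{l:symbol}
Let $0<s<1$ and $b=3-2s$.
\begin{itemize}
\item[(i)] For every $\tau>0$, we have $\min_{\xi\in\T}\sum_{n\in\Z}B_ne^{in\xi}>0$.
\item[(ii)] Let $\max\{0,s-1/2\}<\sigma_1<1/2$. For all small $\tau>0$, the function $\Lambda(\sigma)=\sum_{n\in\Z}L_ne^{\sigma\tau n}$ has a zero in $(0,\sigma_1)$.
\end{itemize}
\end{lem}

\begin{proof}
The substitution $t=e^x$ and the Beta integral give
\[
\mathcal I(z):=\int_\R\frac{e^{zx}\,dx}{(2\cosh(x/2))^b}=\frac{\Gamma(b/2+z)\Gamma(b/2-z)}{\Gamma(b)},\quad|\operatorname{Re}z|<\frac b2 .
\]
This is positive for imaginary $z$. The Poisson summation formula gives (i).

The function $\Lambda$ is continuous on $[0,\sigma_1]$, and $\Lambda(0)=\sum_nB_n>0$. It suffices to show that $\Lambda(\sigma_1)<0$. Regard $\tau\Lambda(\sigma_1)$ as the difference of two Riemann sums, and apply Fatou's lemma to the second. We obtain
\[
\limsup_{\tau\to0}\tau\Lambda(\sigma_1)\le\mathcal I(\sigma_1)-\mathcal J,\qquad \mathcal J=\int_0^\infty\frac{2\sinh(\sigma_1x)}{(2\sinh(x/2))^b}\,dx .
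\]
If $s\le1/2$, then $b\ge2$ and $\mathcal J=\infty$.

For $s>1/2$ we compute $\mathcal J$ as a function of $b$. When $2\sigma_1<b<1$, the substitution $t=e^{-x}$ and the reflection formula give
\[
\mathcal J=\frac{\Gamma(b/2-\sigma_1)\Gamma(1-b)}{\Gamma(1-b/2-\sigma_1)}-\frac{\Gamma(b/2+\sigma_1)\Gamma(1-b)}{\Gamma(1-b/2+\sigma_1)}=\mathcal I(\sigma_1)\,\frac{\sin\pi\sigma_1}{\sin(\pi b/2)} .
\]
The first and last expressions are analytic in $b$ for $2\sigma_1<\operatorname{Re}b<2$. So they also agree at $b=3-2s\in(1,2)$. There $\sin(\pi b/2)=\sin\pi(s-1/2)<\sin\pi\sigma_1$. Thus $\mathcal J>\mathcal I(\sigma_1)$ in all cases, which proves (ii).
\end{proof}

\begin{thebibliography}{CCCGW12}

\bibitem[ADPMW21]{ADPMW}
W.~Ao, J.~D\'avila, M.~del Pino, M.~Musso, and J.~Wei.
Travelling and rotating solutions to the generalized inviscid surface quasi-geostrophic equation.
\emph{Trans. Amer. Math. Soc.}, 374:6665--6689, (2021).

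\bibitem[AGJ25]{AGJ}
K.~Abe, J.~G\'omez-Serrano, and I.-J. Jeong.
Homogeneous steady states for the generalized surface quasi-geostrophic equations.
arXiv:2510.03009.

\bibitem[BJN26]{BJN}
E.~Bru\`e, R.~Jin, and Q.-H. Nguyen.
Flexibility for the SQG equation with an $L^{4/3+}$ active scalar.
arXiv:2608.16641.

\bibitem[BM20]{BM}
A.~Bressan and R.~Murray.
On self-similar solutions to the incompressible Euler equations.
\emph{J. Differential Equations}, 269:5142--5203, (2020).

\bibitem[BS21]{BS}
A.~Bressan and W.~Shen.
A posteriori error estimates for self-similar solutions to the Euler equations.
\emph{Discrete Contin. Dyn. Syst.}, 41:113--130, (2021).

\bibitem[BSV19]{BSV}
T.~Buckmaster, S.~Shkoller, and V.~Vicol.
Nonuniqueness of weak solutions to the SQG equation.
\emph{Comm. Pure Appl. Math.}, 72:1809--1874, (2019).

\bibitem[CCCGW12]{CCCGW}
D.~Chae, P.~Constantin, D.~C\'ordoba, F.~Gancedo, and J.~Wu.
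Generalized surface quasi-geostrophic equations with singular velocities.
\emph{Comm. Pure Appl. Math.}, 65:1037--1066, (2012).

\bibitem[CFMR05]{CFMR}
D.~C\'ordoba, M.~A. Fontelos, A.~M. Mancho, and J.~L. Rodrigo.
Evidence of singularities for a family of contour dynamics equations.
\emph{Proc. Natl. Acad. Sci. USA}, 102:5949--5952, (2005).

\bibitem[CFMS25]{CFMS}
\'A.~Castro, D.~Faraco, F.~Mengual, and M.~Solera.
Unstable vortices, sharp non-uniqueness with forcing, and global smooth solutions for the SQG equation.
arXiv:2502.10274.

\bibitem[Cho26a]{Cho1}
H.~Choi.
Self-similar solutions of the two-dimensional incompressible Euler equation from large initial data.
arXiv:2607.19700.

\bibitem[Cho26b]{Cho2}
H.~Choi.
Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity.
arXiv:2610.37653.

\bibitem[CMT94]{CMT}
P.~Constantin, A.~J. Majda, and E.~Tabak.
Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar.
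\emph{Nonlinearity}, 7:1495--1533, (1994).

\bibitem[Coi26]{Coi}
M.~P. Coiculescu.
Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II.
arXiv:2610.30655 and arXiv:2611.10211.

\bibitem[Cor90]{Cor}
J.-M. Coron.
Nonuniqueness for the heat flow of harmonic maps.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 7:335--344, (1990).

\bibitem[DGR24]{DGR}
M.~Dai, V.~Giri, and R.-O. Radu.
An Onsager-type theorem for SQG.
Preprint, (2024).

\bibitem[DRY26]{DRY}
L.~De Rosa and U.~K. Yuzbasioglu.
Hamiltonian compactness and dissipation for the generalized SQG equation in the inviscid limit.
arXiv:2604.19732.

\bibitem[FL10]{FL}
R.~L. Frank and E.~H. Lieb.
Inversion positivity and the sharp Hardy--Littlewood--Sobolev inequality.
\emph{Calc. Var. Partial Differential Equations}, 39:85--99, (2010).

\bibitem[GGS24]{GGS}
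C.~Garc\'ia and J.~G\'omez-Serrano.
Self-similar spirals for the generalized surface quasi-geostrophic equations.
\emph{J. Eur. Math. Soc.}, (2024).

\bibitem[GSP26]{GSP}
J.~G\'omez-Serrano and M.~Pasquariello.
Self-similar solutions for the gSQG patch equations.
arXiv:2610.32857.

\bibitem[HQSZ26a]{HQSZ1}
T.~Y. Hou, X.~Qin, P.~Song, and W.~Zhang.
Self-similar solutions of the 2D incompressible Euler equations via a Lagrangian construction.
arXiv:2610.25783.

\bibitem[HQSZ26b]{HQSZ2}
T.~Y. Hou, X.~Qin, P.~Song, and W.~Zhang.
Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity.
arXiv:2610.40553.

\bibitem[IL24]{IL}
P.~Isett and S.-Z. Looi.
A proof of Onsager's conjecture for the SQG equation.
Preprint, (2024).

\bibitem[ISG99]{ISG}
D.~Iftimie, T.~C. Sideris, and P.~Gamblin.
On the evolution of compactly supported planar vorticity.
\emph{Comm. Partial Differential Equations}, 24:1709--1730, (1999).

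\bibitem[J\v{S}15]{JS}
H.~Jia and V.~\v{S}ver\'ak.
Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?
\emph{J. Funct. Anal.}, 268:3734--3766, (2015).

\bibitem[LNX01]{LNX}
M.~C. Lopes Filho, H.~J. Nussenzveig Lopes, and Z.~Xin.
Existence of vortex sheets with reflection symmetry in two space dimensions.
\emph{Arch. Ration. Mech. Anal.}, 158:235--257, (2001).

\bibitem[Mar08]{Mar}
F.~Marchand.
Existence and regularity of weak solutions to the quasi-geostrophic equations in the spaces $L^p$ or $\dot H^{-1/2}$.
\emph{Comm. Math. Phys.}, 277:45--67, (2008).

\bibitem[PC25]{PC}
M.~M.~G. Pascual-Caballo.
Stationary radial homogeneous solutions for the inviscid SQG equation.
arXiv:2510.03108.

\bibitem[Res95]{Res}
S.~G. Resnick.
\emph{Dynamical problems in non-linear advective partial differential equations}.
PhD thesis, University of Chicago, 1995.

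\bibitem[Sch95]{Sch}
S.~Schochet.
The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation.
\emph{Comm. Partial Differential Equations}, 20:1077--1104, (1995).

\bibitem[Sil07]{Sil}
L.~Silvestre.
Regularity of the obstacle problem for a fractional power of the Laplace operator.
\emph{Comm. Pure Appl. Math.}, 60:67--112, (2007).

\bibitem[Vis18]{Vis}
M.~Vishik.
Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II.
arXiv:1805.09426 and arXiv:1805.09440.

\end{thebibliography}

\end{document}
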